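# The $A_1$-conjecture and a Gorenstein–Walter theorem for groups of finite Morley rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $A_1$-conjecture of Deloro and Wiscons, and we show that the configuration CiBo₂ of Cherlin–Jaligot and Deloro–Jaligot does not exist. Both results follow from a classification theorem with no inductive hypothesis, proved by constructing the adjoint module from the generic geometry of involutions. We then prove that a simple $K^*$-group of finite Morley rank with the Sylow 2-subgroup of $\mathrm{PSL}_2(\mathbb C)$ is isomorphic to $\mathrm{PSL}_2(K)$.

## 1. Introduction

The Cherlin–Zilber conjecture asserts that infinite simple groups of finite Morley rank are algebraic. A minimal counterexample is a *$K^*$-group*: its proper infinite definable simple sections are algebraic. If it has involutions, it has *odd type*, meaning that it has involutions but no infinite elementary abelian 2-subgroup [ABC]. Its Prüfer 2-rank is then at most 2 [Bu3]. The first identification problem that remains is that of $\mathrm{PSL}_2$.

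We say that a group of finite Morley rank has **dihedral type** if it is connected, has odd type and Prüfer 2-rank 1, and contains a four-group. Equivalently, it is connected and has the Sylow 2-subgroup of $\mathrm{PSL}_2(\mathbb C)$.

### Previous results

Cherlin and Jaligot [CJ] isolated three non-algebraic configurations for tame minimal simple groups of odd type. Deloro and Jaligot [DJ] obtained the same three without tameness, for $N_\circ^\circ$-groups with soluble connected centralisers of involutions. They named them CiBo₁, CiBo₂ and CiBo₃. In **CiBo₂**, the group has dihedral type, and for each involution $k$ the group $C^\circ(k)$ is an abelian Borel subgroup inverted by the other involutions of $C(k)$. This configuration had not been excluded even for minimal simple groups.

Deloro and Wiscons [DW] formulated the $A_1$-conjecture, which is Corollary 1 below. They showed that its setting carries a generically defined projective geometry which cannot be a genuine one. Zamour proved the conjecture when $G$ is non-soluble and $C$ is soluble but not a Borel subgroup (see [ACD, Fact 2]). Altınel, Corredor and Deloro [ACD] simplified that proof and showed that $\operatorname{rk}G=3\operatorname{rk}C$ in general. In another direction, Karhumäki and Uğurlu [KU] identified $\mathrm{PSL}_2$ in Prüfer rank 1, assuming a supertight automorphism with pseudofinite fixed-point groups.

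### New results

**Theorem A.** *Let $G$ be a group of dihedral type in which a four-subgroup has finite centraliser. Then $G$ is definably isomorphic to $\mathrm{SO}_3(\mathcal O)$, where $\mathcal O$ is a definable commutative local ring with nilpotent maximal ideal and algebraically closed residue field of characteristic not 2.*

Rings such as $K[\varepsilon]/(\varepsilon^2)$ do occur. For an algebraically closed field $K$ of characteristic not 2, we have $\mathrm{SO}_3(K)\cong\mathrm{PGL}_2(K)=\mathrm{PSL}_2(K)$.

**Corollary 1 (the $A_1$-conjecture).** *Let $G$ be a connected group of finite Morley rank and odd type. Let $C<G$ be a definable connected subgroup which meets its distinct conjugates trivially and has finite even index in its normaliser. Then $G\cong\mathrm{PGL}_2(K)$ for an algebraically closed field $K$, and $C$ is a maximal torus.*

With [ACD, Theorem 2], this shows that a definable connected quasi-Frobenius pair of odd type is either a Frobenius pair or $(K^\times<\mathrm{PGL}_2(K))$.

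**Corollary 2.** *The configuration CiBo₂ does not exist.*

**Corollary 3.** *Let $G$ be simple of dihedral type, and let $j\neq k$ be commuting involutions. If $[C^\circ(k),j]$ is abelian, then $G\cong\mathrm{PSL}_2(K)$.*

For $K^*$-groups we need no assumption on centralisers.

**Theorem B.** *A simple $K^*$-group of dihedral type is isomorphic to $\mathrm{PSL}_2(K)$, with $K$ algebraically closed of characteristic not 2.*

Thus a minimal counterexample of odd type and Prüfer 2-rank 1 contains no four-group. We prove nothing about that remaining case, which includes CiBo₁, or about CiBo₃.

### Method

For Theorem A we use the classical three-dimensional geometry on $G$ whose planes are the translates of the set $I$ of involutions, as in [DW]. We regard $I$ as the plane at infinity and add generic points by the parallelogram rule. The group chunk theorem gives a $G$-module, on which the operators $a+a^{-1}$ supply the scalars.

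Theorem B reduces to Corollary 3 by local analysis and a count of involutions in cosets, in the spirit of Bender's proof of the finite Gorenstein–Walter theorem [Be].

## 2. Background

All groups are definable in a group of finite Morley rank, possibly with extra structure. The only exceptions are Sylow 2-subgroups and 2-tori. We write $\langle g\rangle_{\rm def}$ for the definable hull of $g$, $F(X)$ for the connected Fitting subgroup, and $\sigma(X)$ for the soluble radical. We use Zilber's theorems on the definability and connectedness of generated subgroups and commutator subgroups without comment. General references are [BN, ABC].

**Fact 2.1** (see [DJ, §§2.1–2.2] and [BN]). Work in a group with no infinite elementary abelian 2-subgroup.

1. Sylow 2-subgroups are conjugate, are finite extensions of 2-tori, and map onto Sylow 2-subgroups of definable quotients. A group without involutions is uniquely 2-divisible. For a 2-torus $T$, the group $N(T)/C(T)$ is finite.
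2. In a connected group, every 2-element lies in a 2-torus [BC], and centralisers of 2-tori are connected [AB].
3. A definable involutive automorphism of a connected group with finitely many fixed points is inversion.
4. A connected soluble group $X$ normalised by a four-group $V$ is generated by the groups $C_X^\circ(v)$, $1\ne v\in V$.

**Fact 2.2** ([BN, ABC]). Let $X$ be connected and soluble.

1. We have $X'\le F(X)$. The Sylow 2-subgroups of $X$ are connected, and every 2-torus of $F(X)$ is central in $X$.
2. If $Q\le X$ is nilpotent and $Q=N_X^\circ(Q)$, then $X=X'Q$.
3. If $X$ is nilpotent, then $X'$ contains no non-trivial 2-torus, and every proper connected subgroup has infinite index in its normaliser.

**Fact 2.3** (generic types and the Weil–Hrushovski theorem; see [Po, Chapter 5]).

1. Let $p$ be a stationary type with a definable operation $\oplus$ on independent pairs of realisations. Suppose that $a\oplus b$ realises $p$, that any two of $a,b,a\oplus b$ define the third, and that $\oplus$ is associative on independent triples. Then there is a definable bijection from $p$ to the generic type of a connected definable group, carrying $\oplus$ to the group law.
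2. A definable map from the generic type of a connected group to a group, multiplicative on independent pairs, extends uniquely to a definable homomorphism. This is uniform in parameters.
3. A stationary type in a group which is closed under products of independent realisations is the generic type of a connected definable subgroup.

The last two facts are needed only for Theorem B. Let $\pi$ be a prime $p$ or a pair $(0,r)$ with $r\ge1$. For soluble $X$, let $U_\pi(X)$ be the usual $p$-unipotent radical, or Burdges' subgroup $U_{0,r}(X)$. It is definable, connected and definably characteristic, and it is monotone in $X$. A *$U_\pi$-group* is a group $X$ with $U_\pi(X)=X$; the group $U_\pi(X)$ is always one. Let $\bar r(X)$ be the largest $r$ with $U_{0,r}(X)\ne1$, or $0$ if there is none.

**Fact 2.4** ([Bu1, Bu2, Fr]). Let $X$ be connected and soluble.

1. Definable homomorphic images of $U_\pi$-groups are $U_\pi$-groups. For a definable homomorphism $f$, we have $f(U_{0,r}(X))=U_{0,r}(f(X))$.
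2. $U_p(X)$ is nilpotent, and so is $U_{0,r}(X)$ for $r\ge\bar r(X)$. If all $U_\pi(X)$ are trivial, then $X$ is abelian.
3. If $X$ is nilpotent and $U_\pi(X)\neq1$, then $U_\pi(Z(X))\ne1$.
4. If $D<Q$ are nilpotent $U_\pi$-groups, then $D<U_\pi(N_Q(D))$.
5. If $X$ normalises a nilpotent $U_{0,r}$-group $Q$, then $[X,Q]$ is a $U_{0,r}$-group.

**Fact 2.5.**

1. If $L$ is a proper connected subgroup of a $K^*$-group, then $L/\sigma(L)$ is a direct product of simple algebraic groups over definable algebraically closed fields [ABC].
2. A perfect central extension of finite Morley rank of $\mathrm{PSL}_2(K)$ is $\mathrm{SL}_2(K)$ or $\mathrm{PSL}_2(K)$ [AC].
3. Let $K$ be an infinite field of rank $d$. In positive characteristic, all $U_\pi(K^\times)$ are trivial [Wa]. In characteristic 0, the group $K^+$ has no proper non-trivial definable subgroup and is a $U_{0,d}$-group, while $\bar r(K^\times)<d$ and $U_p(K^\times)=1$ [Po, Bu1].

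We often use the following elementary remark. If $j$ inverts a group $Z$ and $g$ normalises $Z$, then $[g,j]$ centralises $Z$.

## 3. The plane of involutions

Let $G$ have dihedral type, and let $I$ be its set of involutions. For $k\in I$ put
$$C_k=C_G^\circ(k),\qquad \ell_k=\{j\in I: j\ne k,\ jk=kj\}.$$
A *flag* is a pair $(j,k)$ with $j\in\ell_k$.

**Lemma 3.1.** *All flags are conjugate. For a flag $(j,k)$:*

1. *$k$ is the only involution of $C_k$;*
2. *$C_G(k)=C_k\rtimes\langle j\rangle$ and $\ell_k=j^{C_k}$;*
3. *$j$ inverts a 2-torus $T\ni k$, and $T\langle j\rangle$ is a Sylow 2-subgroup of $G$.*

*Proof.* The non-trivial 2-tori are conjugate copies of $\mathbb Z(2^\infty)$, so all involutions are conjugate. Let $T\ni k$ be a 2-torus. Every non-trivial 2-torus of $C_k$ is $C_k$-conjugate to $T$, which gives (1).

A Frattini argument gives $C_G(k)=C_kN_G(T)$. The group $C_G(T)$ is connected, so it lies in $C_k$ and its 2-elements lie in $T$. Also $N_G(T)/C_G(T)$ is a finite subgroup of $\mathbb Z_2^\times$, hence of $\{\pm1\}$. Since $j\notin C_k$, we get $C_G(k)=C_k\rtimes\langle j\rangle$.

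Choose $T$ inside a Sylow 2-subgroup of $C_G(k)$ containing $j$. Then (3) follows. The elements of $Tj$ are $T$-conjugate, so Sylow conjugacy gives $\ell_k=j^{C_k}$. ∎

In particular $I$ and $\ell_k$ are infinite of degree 1, and $G$ has no elementary abelian subgroup of order 8. For a four-group $V$ put
$$H=C_G^\circ(V),\qquad h=\operatorname{rk}H,\qquad x=\operatorname{rk}\ell_k=\operatorname{rk}C_k-h.$$
By (1), $H$ has no involutions.

A connected group has dihedral type exactly when it contains $(\mathbb Z/2)^2$ but neither $(\mathbb Z/2)^3$ nor $(\mathbb Z/4)^2$. So the hypothesis passes to elementary extensions. Until the end of Section 4 we work in a monster model. The rank formulas, Lemmas 3.3 and 3.4, and Theorem A descend to the original group. A *generic pair* means a generic element of $I\times I$.

**Lemma 3.2.**

1. *If $(i,j)$ is a generic pair, then $i$ and $j$ do not commute, and $\ell_i\cap\ell_j$ has exactly one element, denoted $i\times j$. It lies in $\langle ij\rangle_{\rm def}$.*
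2. *If $k$ is generic in $I$ and $i,j$ are independent generics of $\ell_k$ over $k$, then $(i,j)$ is a generic pair and $k=i\times j$.*
3. *$\operatorname{rk}I=2x$ and $\operatorname{rk}G=3x+h$.*

*Proof.* Suppose that $i,j\in I$ do not commute and that $\langle ij\rangle_{\rm def}$ contains an involution $m$. Then $m\in\ell_i\cap\ell_j$. Any other $m'\in\ell_i\cap\ell_j$ would commute with $m$. The four-group $\langle m,m'\rangle$ would then contain both $i$ and $j$, which is impossible. So $\ell_i\cap\ell_j=\{m\}$.

If generic pairs commuted, the chain condition on centralisers would give an involution centralising $I$. All involutions would then commute, contrary to Lemma 3.1(3).

Suppose that $\langle ij\rangle_{\rm def}$ has no involution for generic pairs. We use an argument from [BBC]. Take a flag $(j,k)$ with $k$ generic, and $g\in G$ generic over it. Let $s$ be the unique square root of $kk^g$ in $\langle kk^g\rangle_{\rm def}$. Then $k^s=k^g$, so $gs^{-1}\in C_G(k)$. An automorphism of the model fixing $j,k$ and sending $g$ to $jg$ fixes $k^g$, and hence fixes $s$. So $gs^{-1}\in C_k$ if and only if $jgs^{-1}\in C_k$. This contradicts Lemma 3.1(2), and proves (1). It follows that $2\operatorname{rk}I\le\operatorname{rk}I+2x$.

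Now take $i,j,k$ as in (2). If $\langle ij\rangle_{\rm def}$ has no involution, it equals $\langle (ij)^2\rangle_{\rm def}$, and so $k\in\langle ijk\rangle_{\rm def}$. But $(i,j)$ and $(i,jk)$ have the same type. So $\langle ij\rangle_{\rm def}$ does contain an involution. As $j\notin\{i,ik\}$, the first paragraph gives $\ell_i\cap\ell_j=\{k\}$. Hence $\operatorname{rk}(i,j)=\operatorname{rk}I+2x$, and (2) and (3) follow. ∎

There is only one type of generic pairs, so every generic pair arises as in (2). In particular, if $i$ is generic and $j$ is generic over a set $B\ni i$, then $i\times j$ is generic in $\ell_i$ over $B$. The formula in (3) extends [ACD, Theorem 3].

**Lemma 3.3.** *If $1\ne k\in V$, no proper definable connected subgroup contains both $V$ and $C_k$. In particular $G=\langle C_j,C_k\rangle$ for every flag $(j,k)$.*

*Proof.* Such a subgroup has dihedral type with the same $x$ and $h$, so it has the same rank as $G$. ∎

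Put $R_k=[C_k,j]$ for $j\in\ell_k$. This connected normal subgroup of $C_G(k)$ does not depend on $j$. It is generated by elements inverted by $j$.

**Lemma 3.4.** *If $G$ is simple and $R_k$ is abelian, then $H=1$.*

*Proof.* Here $j$ inverts $R_k$, so $\ell_k=jR_k$. Let $p$ be the type of the product of a generic pair. It is stationary and invariant under conjugation. By Lemma 3.2, its realisations are the elements $g$ generic in $R_m$ over a generic $m\in I$, and $m$ is the unique involution of $\langle g\rangle_{\rm def}$. So $\operatorname{rk}p=3x$.

Let $g,g'$ be independent realisations, with involutions $m,m'$, and let $n=m\times m'$. Then $gn\in\ell_m$ and $ng'\in\ell_{m'}$. The tuple $(m,m',gn,ng')$ defines $(g,g')$, so it has rank $6x$. Over $(gn,ng')$, the pair $(m,m')$ has rank at most $2x$. Hence $(gn,ng')$ is a generic pair, and $gg'$ realises $p$.

By Fact 2.3(3), $p$ is the generic type of a definable normal subgroup. Therefore $\operatorname{rk}G=3x$. ∎

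## 4. Proof of Theorem A

Assume $H=1$, and write $A_k=C_k$ and $c=x$. By Fact 2.1(3), $A_k$ is abelian and inverted by every $j\in\ell_k$. Thus $\ell_k=jA_k$, and
$$\operatorname{rk}A_k=c,\qquad \operatorname{rk}I=2c,\qquad\operatorname{rk}G=3c.$$

### 4.1. Lines and planes

Call $g$ *regular* if $g^2\ne1$ and $g\in A_k$ for some involution $k\in\langle g\rangle_{\rm def}$. Then $C_G(g)=A_k$, and the involutions inverting $g$ are exactly those of $\ell_k$. We write $\iota(g)=k$; this is the only involution commuting with $g$.

If $k$ is generic and $g$ is generic in $A_k$ over $k$, then Lemma 3.2 shows that $g$ is regular with $\iota(g)=k$. So $\operatorname{rk}(g)=3c$. Hence these are exactly the generic elements of $G$.

A *plane* is a set $pI$ with $p\in G$. If $g^{-1}g'$ is regular, the *line* through $g$ and $g'$ is
$$g\vee g'=gA_{\iota(g^{-1}g')}.$$

**Lemma 4.1.**

1. *For a generic pair $(i,j)$, we have $A_i\cap A_j=1$ and $iA_j\cap I=\{i\}$.*
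2. *If $g,g'\in pI$ and $g^{-1}g'$ is regular, then $g\vee g'=p\,\ell_{\iota(g^{-1}g')}\subseteq pI$.*
3. *If $p_1,p_2,p_3$ are independent generics of $G$, the planes $p_1I,p_2I,p_3I$ have exactly one common point.*
4. *If $(g,t)$ is generic in $G\times I$ and $m=\iota(g^{-1}t)$, then $gA_m\cap I=\{t\}$ and $(g,m)$ is generic in $G\times I$. Every generic $(g,m)$ arises in this way.*

*Proof.* (1) The singleton $\ell_i\cap\ell_j$ is a coset of $A_i\cap A_j$, so this group is trivial. Suppose $ia\in I$ with $a\in A_j$. Both $i$ and $n=i\times j$ invert $a$, so $in$ centralises $a$. By Lemma 3.2(2), $(in,j)$ is a generic pair. Thus $a^2\in A_{in}\cap A_j=1$, and $a\in\{1,j\}$. As $i$ and $j$ do not commute, $a=1$.

(2) The involution $p^{-1}g$ inverts $g^{-1}g'=(p^{-1}g)(p^{-1}g')$. So it lies in $\ell_{\iota(g^{-1}g')}$.

(3) If $p^{-1}q$ is regular and $t\in I$, then $pt\in qI$ if and only if $t$ inverts $p^{-1}q$. So the intersection is $p_1(\ell_m\cap\ell_{m'})$, where $m=\iota(p_1^{-1}p_2)$ and $m'=\iota(p_1^{-1}p_3)$ form a generic pair.

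(4) The pair $(t,m)$ is generic and $gA_m=tA_m$, so (1) gives $gA_m\cap I=\{t\}$. Hence $t$ and $m$ are interdefinable over $g$. The last assertion holds because $G\times I$ has a unique generic type. ∎

### 4.2. The parallelogram law

**Lemma 4.2.** *Let $u,v$ be independent generics of $G$. Put $i=\iota(u)$, $j=\iota(v)$ and $k=i\times j$. The lines $u\vee j$ and $v\vee i$ meet in exactly one point $s$, denoted $u\oplus v$. Moreover:*

1. *Over $k$, the elements $u,v$ are independent generics of $kI$, and $s$ is generic in $kI$. Also $s$ is generic in $G$ and $\iota(s)\in\ell_k$.*
2. *The lines $s\vee j$ and $s\vee i$ are defined, with $(s\vee j)\cap A_i=\{u\}$ and $(s\vee i)\cap A_j=\{v\}$.*
3. *Any two of $u,v,s$ define the third.*

*Proof.* Write $\Lambda=u\vee j=uA_m$ and $\Lambda'=v\vee i=vA_{m'}$. By Lemma 4.1(4), $\Lambda\cap I=\{j\}$ and $(i,m)$ is a generic pair. So
$$\Lambda\cap A_i=u(A_m\cap A_i)=\{u\}.$$
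The symmetric statements hold for $\Lambda'$. Thus the two lines determine $i$ and $j$, and then $u$ and $v$.

The plane $kI$ contains $A_i=k\ell_i$ and $A_j=k\ell_j$. Lemma 4.1(2) gives $\Lambda=k\ell_m$ and $\Lambda'=k\ell_{m'}$. So $(k,m,m')$ defines $(u,v)$, which has rank $6c$. Hence $k,m,m'$ are independent generic involutions. The two lines therefore meet exactly in
$$s=kn,\qquad\text{where } n=m\times m'.$$
The pair $(k,n)$ is generic, $\iota(s)=k\times n$, and $\operatorname{rk}(u,v/k)=4c$. This proves (1).

Since $k$ is generic over $(m,n)$, the involutions $\iota(s)$ and $m$ are independent generics of $\ell_n$ over $n$. So $n=\iota(s)\times m$, and $\operatorname{rk}(s,m)=\operatorname{rk}(k,n,m)=5c$. By Lemma 4.1(4) applied to $sA_m=\Lambda$, the pair $(s,j)$ is generic in $G\times I$ and $s\vee j=\Lambda$. With symmetry, this proves (2).

By (2), $\operatorname{rk}(s/u,m)=\operatorname{rk}(s/u,j)\ge\operatorname{rk}(v/u,j)=c$. Thus $u^{-1}s$ is generic in $A_m$ over $m$, and $m=\iota(u^{-1}s)$. So $(u,s)$ defines $m$, then $j$, and then $v$. Symmetry gives (3). ∎

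The operation $\oplus$ is commutative. By Lemma 4.1(2),
$$\text{a plane containing $u$ and $\iota(v)$ contains $u\oplus v$.}\tag{4.1}$$

**Lemma 4.3.** *Let $u_1,u_2,u_3$ be independent generics of $G$, and put $i_r=\iota(u_r)$. Then*
$$(u_1\oplus u_2)\oplus u_3=u_1\oplus(u_2\oplus u_3),$$
*and this element is generic over $(i_1,i_2,i_3)$.*

*Proof.* Put $k_1=i_2\times i_3$, and define $k_2,k_3$ cyclically. Over $i_3$, the involutions $k_1,k_2$ are independent generics of $\ell_{i_3}$. So $i_3=k_1\times k_2$, and cyclically.

Apply Lemma 4.1(4) to the generic element $(u_r^{-1},k_r)$ of $G\times I$. We get a unique expression $u_r=a_rt_r$ with $a_r\in A_{k_r}$ and $t_r\in I$. Moreover $\iota(a_r)=k_r$, and $t_r$ is generic over $u_r$. The plane $a_rI$ contains $u_r$ and $\ell_{k_r}=a_r\ell_{k_r}$. By Lemma 4.1(1),
$$a_rI\cap A_{i_r}=a_r(I\cap t_rA_{i_r})=\{u_r\}.$$
So $(a_1,a_2,a_3)$ defines the $k_r$, then the $i_r$, and then the $u_r$. Hence the $a_r$ are independent generics, and the three planes $a_rI$ have a unique common point.

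Let $s=(u_1\oplus u_2)\oplus u_3$. The plane $a_1I$ contains $u_1,i_2,i_3$, so it contains $s$ by (4.1) applied twice. The same argument applies to $a_2I$. The plane $a_3I$ contains $u_3$ and $\iota(u_1\oplus u_2)\in\ell_{k_3}$, so it also contains $s$. Thus $s$ is the common point. This description is symmetric in the indices, which proves associativity.

Over the other two $u$'s, the element $s$ is interdefinable with $u_r$. So $s$ is generic over $k_r$, and $a_r$ is the unique $a\in A_{k_r}$ with $s\in aI$. Hence $(s,i_1,i_2,i_3)$ defines $(u_1,u_2,u_3)$, and $\operatorname{rk}(s/i_1,i_2,i_3)=9c-6c=3c$. ∎

### 4.3. The module

By Fact 2.3(1), there are a connected abelian group $W$ of rank $3c$ and a definable bijection $\varphi$ between the generic types of $G$ and $W$ such that
$$\varphi(u\oplus v)=\varphi(u)+\varphi(v).$$
We add any parameters needed to the language.

The construction of $\oplus$ commutes with conjugation. By Fact 2.3(2), $G$ therefore acts definably on $W$, with
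$$g\,\varphi(u)=\varphi(gug^{-1})\tag{4.2}$$
for $u$ generic over $g$. The action is faithful by Lemma 4.1(1).

In fact (4.2) holds *whenever $u$ and $gug^{-1}$ are both generic*, even if $u$ depends on $g$. Indeed, take $v$ generic over $(g,u)$. Both $v$ and $u\oplus v$ are generic over $g$. Apply (4.2) to them and subtract.

**Lemma 4.4.** *There are $G$-equivariant definable families $(W_k)_{k\in I}$ and $(P_k)_{k\in I}$ of connected subgroups of $W$, of ranks $c$ and $2c$ respectively, with the following properties.*

1. *For generic $k$, the map $\varphi$ sends the generic types of $A_k$ and $kI$ to those of $W_k$ and $P_k$.*
2. *$A_k$ centralises $W_k$, and $W_i\cap W_j=0$ for a generic pair $(i,j)$.*
3. *$C_{P_k}(j)=W_j$ for every flag $(j,k)$.*
4. *$W$ is uniquely 2-divisible, $k$ inverts $P_k$, and $W=W_k\oplus P_k$. For a flag $(j,k)$, we have $P_k=W_j\oplus W_{jk}$.*

*Proof.* Let $k$ be generic. By Lemma 4.2(1) and Fact 2.3(3), $\varphi$ sends the generic type of $kI$ to that of a connected subgroup $P_k$ of rank $2c$. Let $q_k$ be the image of the generic type of $A_k$, and let $W_k$ be its stabiliser under translation.

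By the strong form of (4.2), we have $gP_k=P_{gkg^{-1}}$ and $gW_k=W_{gkg^{-1}}$ whenever $gkg^{-1}$ is also generic. So both families extend equivariantly to all of $I$. Elements of $W_k$ are differences of realisations of $q_k$, so $A_k$ centralises $W_k$, again by (4.2).

In the notation of Lemma 4.3, the element $\sum\varphi(u_r)$ lies in $P_{k_2}+P_{k_3}$ and is generic over $(k_2,k_3)$. So $P_{k_2}+P_{k_3}=W$, and $P_{k_2}\cap P_{k_3}$ has rank $c$. This intersection contains $\varphi(u_1)$, which has rank $c$ over $(i_1,i_2,i_3)$. Hence
$$W_{i_1}=(P_{k_2}\cap P_{k_3})^\circ.$$
By conjugacy, each $W_j$ is connected of rank $c$, and $W_j\le P_k$ for every flag $(j,k)$.

Let $(i,j)$ be a generic pair and $z\in W_i\cap W_j$. Take $(u,v)$ generic in $A_i\times A_j$ over $(i,j,z)$. Then $\varphi(u)+z=\varphi(u')$ and $\varphi(v)-z=\varphi(v')$ for another such pair $(u',v')$. We have $u\oplus v=u'\oplus v'$, so $u=u'$ by Lemma 4.2(2). Thus $z=0$, proving (2).

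For (3), we may take $k=j\times j'$ with $(j,j')$ a generic pair. Then $P_k=W_j\oplus W_{j'}$ by rank. An element of $W_{j'}$ fixed by $j$ lies in $W_{j'}\cap W_{jj'j}$. Write $j=j'a$, with $a$ generic in $A_k$ over $(k,j')$. Then $jj'j=j'a^2$, and $a^2$ is also generic because squaring has finite kernel. So $(j',jj'j)$ is a generic pair, and the intersection is zero. This proves (3).

For $u$ generic in $A_j$ over $(j,j')$, the element $\varphi(u)\in P_k$ is fixed by $j$. It therefore lies in $W_j$, which completes (1).

For (4), note that $k$ preserves $W_j$ and $W_{j'}$. If $z\in W_j$ is fixed by $k$, then $z\in C_{P_k}(jk)=W_{jk}$. So $z$ is fixed by $\langle A_j,A_{jk}\rangle=G$. It then lies in every $W_m$, and is zero by (2). The same holds for $W_{j'}$, so $C_{P_k}(k)=0$.

It follows that $k$ inverts $P_k$, that $P_k$ has no involutions, and that $W=W_k\oplus P_k$. As $W_k\le P_j$, the group $W$ has no involutions. Finally, $W_j$ and $W_{jk}$ are the two eigenspaces of $j$ on $P_k$. ∎

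### 4.4. The scalars

**Lemma 4.5.** *For $k\in I$ and $a\in A_k$, there is a unique endomorphism $\tau_a$ of $W$ which commutes with $G$ and equals $a+a^{-1}$ on $P_k$. The $\tau_a$ are uniformly definable and commute with each other.*

*Proof.* The translates of $P_k$ generate $W$, which gives uniqueness.

For $m=gkg^{-1}$ put $\sigma_m=g(a+a^{-1})g^{-1}\in\operatorname{End}(W)$. This is well defined because $C_G(k)$ preserves $\{a,a^{-1}\}$. The map $\sigma_m$ preserves $P_m$ and commutes with $C_G(m)$. So it preserves $W_j=C_{P_m}(j)$ for each $j\in\ell_m$.

For fixed $j$, the group $A_j$ is transitive on $\ell_j$ and centralises $W_j$. Hence the restriction of $\sigma_m$ to $W_j$ is the same for all $m\in\ell_j$. Call it $f_j$.

For $u$ generic over $(a,k)$, put $f(\varphi(u))=f_{\iota(u)}(\varphi(u))$. Let $u,v$ be independent such generics and $m=\iota(u)\times\iota(v)$. By Lemma 4.2(1), $f$ agrees with the single endomorphism $\sigma_m$ at $\varphi(u)$, $\varphi(v)$ and $\varphi(u\oplus v)$. So $f$ is generically additive, and it extends to a definable endomorphism $\tau_a$.

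This endomorphism commutes with each $g\in G$, as one checks on generic elements. It agrees with $f_j$ on $W_j$ for generic $j$, and hence for all $j$ by equivariance. So it equals $a+a^{-1}$ on $P_k$.

By uniqueness, conjugating $(a,k)$ does not change $\tau_a$. To check commutativity we may therefore take $a,b$ in the same $A_k$. Then $\tau_a$ and $\tau_b$ commute on $P_k$, and hence on $W$. ∎

Let $\mathcal O\subseteq\operatorname{End}(W)$ be the ring generated by the $\tau_a$ and the inverses of those which are bijective. It is commutative, contains $\tau_1^{-1}=1/2$, and commutes with $G$. It preserves each $W_k=C_W(k)$ and acts faithfully on it.

Choose $V=\{1,v_1,v_2,v_3\}$ with $v_3$ generic and $v_2$ generic in $\ell_{v_3}$. We abbreviate the subscript $v_r$ to $r$. Choose $\omega\in A_3$ of order 4. It exchanges $W_1$ and $W_2$, and $\omega^2=-1$ on $P_3$.

For $a\in A_3$ put $\alpha_a=\tau_a/2$ and $\beta_a=\tau_{a\omega^{-1}}/2$. On $P_3$ we have
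$$a=\alpha_a+\beta_a\omega,\qquad a^{-1}=\alpha_a-\beta_a\omega,\qquad\text{so}\quad\alpha_a^2+\beta_a^2=1.\tag{4.3}$$

**Lemma 4.6.** *The ring $\mathcal O$ and its action are definable, and $W_1$ is a free $\mathcal O$-module of rank one.*

*Proof.* Let $w,w'$ be independent generics of $W_1$ over $(V,\omega)$. Then $w+\omega w'$ is generic in $P_3$, so it equals $\varphi(v_3n)$ for some $n\in I$ generic over $V$. It therefore lies in $W_j$, where $j=v_3\times n$ is generic in $\ell_3$ over $V$.

Write $j=av_1a^{-1}$ with $a\in A_3$. Then $W_j=aW_1$. By (4.3), $w=\alpha_az$ and $w'=\beta_az$ for some $z\in W_1$.

The pair $(j,v_2)$ is generic, so $aW_1\cap W_2=0$. Hence $\alpha_a$ is injective on $W_1$, and therefore on $W=W_1\oplus W_2\oplus W_3$. As $W$ is connected, $\alpha_a$ is bijective. Thus $w'=\beta_a\alpha_a^{-1}w$.

Fix $w$. Every element of $W_1$ is a sum of two generics over $(V,\omega,w)$, so $\mathcal Ow=W_1$. By commutativity and faithfulness, $\lambda\mapsto\lambda w$ is a bijection $\mathcal O\to W_1$. In particular, every element of $\mathcal O$ has the form $\beta_a\alpha_a^{-1}+\beta_b\alpha_b^{-1}$. This gives definability. ∎

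### 4.5. Identification

Let $\omega'\in A_2$ have order 4. Then $e_1=w$, $e_2=\omega w$, $e_3=\omega'w$ is an $\mathcal O$-basis of $W$, in which $V$ is diagonal. By (4.3), an element $a\in A_3$ fixes $e_3$ and acts on $(e_1,e_2)$ by
$$\begin{pmatrix}\alpha_a&-\beta_a\\ \beta_a&\alpha_a\end{pmatrix},\qquad\alpha_a^2+\beta_a^2=1.$$
Similarly, $A_2$ fixes $e_2$ and acts by such matrices on $(e_1,e_3)$. Lemma 3.3 gives $G\le\mathrm{SO}_3(\mathcal O)$.

The additive group of $\mathcal O$ is connected of rank $c$. So finitely generated ideals are definable and connected, and chains of them have length at most $c$. Thus every ideal is finitely generated and $\mathcal O$ is Artinian. Its radical $J$ is nilpotent, and $\mathcal O/J$ is a finite product of infinite fields. These have characteristic not 2, and are algebraically closed by Macintyre's theorem.

Let $\Gamma_n$ be the group of matrices in $\mathrm{SO}_3(\mathcal O)$ congruent to $1$ modulo $J^n$. Then $\Gamma_0/\Gamma_1$ embeds in $\mathrm{SO}_3(\mathcal O/J)$. For $n\ge1$, the group $\Gamma_n/\Gamma_{n+1}$ embeds in the group of skew-symmetric $3\times3$ matrices over $J^n/J^{n+1}$.

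These target groups are connected, and their ranks add up to $3c=\operatorname{rk}G$. So each $G\cap\Gamma_n$ maps onto the corresponding target. It follows that $G=\mathrm{SO}_3(\mathcal O)$ and that $G$ maps onto $\mathrm{SO}_3(\mathcal O/J)$. Since the Prüfer 2-rank is 1, the ring $\mathcal O/J$ is a single field. This proves Theorem A. ∎

**Proof of Corollary 1.** By [DW, Proposition 1], $G$ has dihedral type, $C=C_k$ for an involution $k$, and $N_G(C)\setminus C$ inverts $C$. So Theorem A applies, and we may take $k=v_3$.

Suppose $J\ne0$. The last non-trivial $\Gamma_n$ is a connected abelian group $(J^n)^3$, and $k$ centralises one factor and inverts the other two. Take $1\neq a\in C\cap\Gamma_n$. The trivial intersection property gives $\Gamma_n\le C_G^\circ(a)\le N_G^\circ(C)=C$, a contradiction. So $\mathcal O$ is a field. ∎

**Proof of Corollary 2.** Theorem A applies to CiBo₂. In $\mathrm{SO}_3(\mathcal O)$, the group $C_k$ lies properly in the preimage of a Borel subgroup of $\mathrm{SO}_3(\mathcal O/J)$. That preimage is connected and soluble, so $C_k$ is not a Borel subgroup. ∎

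**Proof of Corollary 3.** Apply Lemma 3.4 and Theorem A. Simplicity forces $\Gamma_1=1$. ∎

## 5. Proof of Theorem B

Suppose that $G$ is a counterexample. Fix a four-group $V=\{1,i,j,k\}$ and keep the notation of Section 3. Whatever we define or prove for $k$ applies equally to $i$ and $j$.

A *$V$-subgroup* is a proper definable connected subgroup normalised by $V$. By simplicity, centralisers of non-trivial elements and normalisers of non-trivial proper subgroups are proper.

### 5.1. The $V$-subgroups

**Lemma 5.1.** *A non-soluble $V$-subgroup $L$ contains $V$. Moreover $L/\sigma(L)\cong\mathrm{PSL}_2(K)$ with $\operatorname{char}K\ne2$, and $\sigma(L)$ has no involutions.*

*Proof.* Fact 2.5(1) and the structure of the Sylow 2-subgroups identify the quotient. Its Sylow 2-subgroup is infinite and non-abelian, so $L$ contains a Sylow 2-subgroup of $G$. Hence the 2-group $LV/L$ is trivial. The involutions of $L$ are conjugate in $L$, and its Sylow 2-subgroups are generated by involutions. So no involution lies in $\sigma(L)$. ∎

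In particular, $C_k$ and $H$ are soluble. By Corollary 3, $R_k$ is non-abelian, so
$$Y_k:=C^\circ_{R_k}(j)\ne1.$$
The group $Y_k\le H$ is 2-divisible, and $j$ inverts $R_k/R_k'$. Hence $Y_k\le R_k'\le F(C_k)$.

Since $C_k$ is non-abelian, we can choose $\pi$ with $U_\pi(C_k)\ne1$. Take $\pi$ to be a prime if possible. Otherwise take $\pi=(0,r)$ with $r=\bar r(C_k)$. Write $U=U_\pi$, and call a $V$-subgroup **heavy** if it is a nilpotent $U_\pi$-group.

*If $X$ is a soluble $V$-subgroup, then $U(X)$ is heavy.* For prime $\pi$ this is Fact 2.4(2). Otherwise it suffices to show that $s=\bar r(X)$ is at most $r$. If $s>0$, then $X$ contains a non-trivial abelian $V$-invariant $U_{0,s}$-group $Z$. Some involution $v\in V$ does not invert $Z$. Then $\{zz^v:z\in Z\}$ is a non-trivial $U_{0,s}$-subgroup of $C_v$, so $s\le r$.

Consider the following condition on a definable field $K$:
$$\pi=(0,r),\qquad\operatorname{char}K=0,\qquad\operatorname{rk}K>r.\tag{$\dagger$}$$
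Call a subgroup $E$ **large** if $V\le E\cong\mathrm{PSL}_2(K)$ with $K$ satisfying $(\dagger)$. Call a $V$-subgroup **split** if it has the form $E\times S$ with $E$ large and $S\le H$.

**Lemma 5.2.**

1. *A non-split $V$-subgroup $L$ has a largest heavy subgroup $\theta(L)$, and $\theta(L)\trianglelefteq L$.*
2. *A $V$-subgroup containing a large subgroup $E$ has the form $E\times S$ with $S\le H$.*

*Proof.* We first show that a $V$-subgroup $L$ is split if $L/\sigma(L)\cong\mathrm{PSL}_2(K)$ with $K$ satisfying $(\dagger)$.

Put $d=\operatorname{rk}K$ and $S=\sigma(L)^\circ$, so that $\bar r(S)\le r<d$. Let $X$ be the connected preimage of a maximal unipotent subgroup $K^+$. Then $\bar r(X)=d$, and $U_{0,d}(X)$ is nilpotent and maps onto $K^+$. By Fact 2.4(5), $[S,U_{0,d}(X)]$ is a $U_{0,d}$-subgroup of $S$, so it is trivial.

Hence the normal subgroup $C_L^\circ(S)$ covers $L/\sigma(L)$. So does the last term $E$ of its derived series. As $L$ is connected, $[\sigma(L),E]\le S$, and the three subgroups lemma gives $[\sigma(L),E]=1$. By Fact 2.5(2) and Lemma 5.1, $E\cong\mathrm{PSL}_2(K)$. Thus $L=E\times S$. Since $S$ has no involutions, $V\le E$, and so $S\le H$.

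(1) If all heavy subgroups of $L$ lie in $\sigma(L)$, take $\theta(L)=U(\sigma(L))$. Otherwise some heavy subgroup has non-trivial image in $\mathrm{PSL}_2(K)$. A connected soluble subgroup of $\mathrm{PSL}_2(K)$ normalised by a four-group lies in a torus, because Borel subgroups contain no four-group. So $U(K^\times)\ne1$. By Fact 2.5(3), $K$ satisfies $(\dagger)$, and $L$ is split.

(2) Let $L\ge E$ be a $V$-subgroup. The group $E\cong\mathrm{PSL}_2(K)$ embeds in $L/\sigma(L)\cong\mathrm{PSL}_2(K_1)$. Taking derived subgroups of Borel subgroups embeds $K^+$ definably in $K_1^+$. So $K_1$ has characteristic 0 and the same rank as $K$. Therefore $L$ is split, and its simple factor contains $E$ and has the same rank as $E$. ∎

The next lemma is a version of Jaligot's uniqueness lemma.

**Lemma 5.3.** *Let $Z\ne1$ be a heavy subgroup which centralises no large subgroup; this holds in particular if $Z\not\le H$. Then $Z$ lies in a unique maximal heavy subgroup $Q$. Every non-split $V$-subgroup containing $Z$ normalises $Q$.*

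*Proof.* If $D\ge Z$ is heavy, then $N_G^\circ(D)$ is not split, since a soluble normal subgroup of $E\times S$ centralises $E$.

Suppose $Q_1\ne Q_2$ are maximal heavy subgroups containing $Z$, chosen with $D=U(Q_1\cap Q_2)$ of maximal rank. Both groups $U(N_{Q_1}(D))$ and $U(N_{Q_2}(D))$ properly contain $D$ and lie in $\theta(N_G^\circ(D))$. A maximal heavy subgroup containing the latter must then equal both $Q_1$ and $Q_2$, a contradiction.

Let $L\ge Z$ be a non-split $V$-subgroup. Choose $D\ge\theta(L)$ maximal among the heavy subgroups normalised by $L$. Then $\theta(N_G^\circ(D))=D$, so $D=Q$ by Fact 2.4(4). ∎

Choose $Q_k\ge U(C_k)$ maximal among the heavy subgroups normalised by $C_k$. Put
$$M_k=N_G^\circ(Q_k),\qquad Z_k=U(Z(F(M_k))).$$
By Lemmas 3.3 and 5.1, $M_k$ is soluble. Thus $U(M_k)=Q_k$, and $Q_k$ is a maximal heavy subgroup. By Lemma 3.3, the groups $Q_i,Q_j,Q_k$ are distinct. The group $Z_k\le Q_k$ is non-trivial, heavy and abelian. It is normal in $M_kV$ and centralised by $M_k'$.

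### 5.2. A large subgroup centralising $H$

**Lemma 5.4.** *$H$ centralises a large subgroup.*

*Proof.* Suppose not. Then no $V$-subgroup containing $H$ is split.

We have $U(H)\le Q_i\cap Q_k$. If $U(H)\ne1$, it centralises a large subgroup by Lemma 5.3. Then $N_G^\circ(U(H))\ge H$ is split by Lemma 5.2(2), a contradiction. So $U(H)=1$, and Lemma 5.3 applies to every non-trivial heavy subgroup.

The heavy subgroup $\{zz^j:z\in Z_k\}$ lies in $Q_j\cap Q_k$, so it is trivial. Thus $j$ inverts $Z_k$, and so does $i$. Consequently $[M_k,i]$ and $[M_k,j]$ centralise $Z_k$.

Next, the group $X=C_G^\circ(Z_i,Z_k)$ is trivial. Otherwise $N_G^\circ(X)$ is a $V$-subgroup containing $H$, $Z_i$ and $Z_k$. It is not split, so $Z_i$ and $Z_k$ lie in a common heavy subgroup. This forces $Q_i=Q_k$.

Since $H'\le M_i'\cap M_k'$, it follows that $H$ is abelian. So $C_G^\circ(Y_k)$ contains $H$ and $Z_k$, and it lies in $M_k$ by Lemma 5.3. By symmetry,
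$$C_G^\circ(H)\le M_i\cap M_j\cap M_k.$$
Then $[C_G^\circ(H),j]$ centralises $Z_i$ and $Z_k$, so it is trivial. By symmetry again, $C_G^\circ(H)=H$.

For $v\in V$, the connected group $[N_G^\circ(H),v]$ centralises $H$, so it lies in $H$. Its generators are both inverted and centralised by $v$, and hence are trivial. So $N_G^\circ(H)=H$.

By Fact 2.2(2), $C_k=C_k'H$, and therefore $R_k\le F(C_k)$. But $R_k$ contains the 2-torus $T$ of Lemma 3.1(3). So $T$ is central in $C_k$, and $T\le C_G^\circ(H)=H$. This is impossible, since $H$ has no involutions. ∎

Fix a large subgroup $E\cong\mathrm{PSL}_2(K)$ centralising $H$. Put
$$d=\operatorname{rk}K>r,\qquad N=E\times H,\qquad A=C_E^\circ(k).$$
The subgroup $N$ is proper and has rank $3d+h$, so $x>d$. By Lemma 5.2(2), every proper connected subgroup containing $E$ lies in $N$. We will use three consequences.

- The groups $N_G^\circ(E)$, $C_G^\circ(y)$ for $1\neq y\in H$, and $N_G^\circ(Y)$ for $1\ne Y\le H$, all lie in $N$.
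- If $H\cap H^g\ne1$, then $E^g\le N$. So $g$ normalises $E$, and hence $H=C_G^\circ(E)$.
- $(N\cap M_k)^\circ=(N\cap C_k)^\circ=A\times H$, since soluble $V$-subgroups of $E$ lie in tori.

### 5.3. Two rank estimates

**Lemma 5.5.** $x>2d$.

*Proof.* Put $F=F(C_k)$, $Y=(F\cap H)^\circ$ and $F_0=(F\cap N)^\circ$. Then $1\neq Y_k\le Y\le F_0\le A\times H$.

The group $D=N^\circ_{C_k}(F_0)$ is not contained in $N$. If $F_0=F$ this follows from $x>d$, and otherwise from Fact 2.2(3). So $D_0=N_D(E)$ has infinite index in $D$. For $g\in D\setminus D_0$, the group $Y^g\le F_0$ meets $H$ trivially, so it has infinite projection to $A$.

Let $\Pi$ be the set of involutions of $E$ outside $N_E(A)$. It has rank $2d$. For $t\in\Pi$ we have $C_A(t)=1$, and so $C_{F_0}^\circ(t)=Y$. Thus $C_{F_0}^\circ(t)=Y^g$ whenever $g\in D$ and $t\in\Pi^g$. It follows that the sets $\Pi^g$ for distinct cosets $D_0g$ are disjoint. Therefore
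$$\Omega=\bigcup_{g\in D\setminus D_0}\Pi^g$$
has rank greater than $2d$.

For $t\in I$, let $B_t$ be the projection of $C_N^\circ(t)$ to $E$. It is connected and soluble, with $\bar r(B_t)\le r<d$. So it lies in a Borel subgroup of $E$, and it meets the unipotent radical trivially by Fact 2.5(3). Hence $B_t$ is abelian.

For $t\in\Omega$, the group $B_t$ contains an infinite subgroup of $A$, so $C_E(B_t)=A$. Thus $t^e$ determines $A^e$, for $t\in\Omega$ and $e\in E$. The conjugation map $\Omega\times E\to I$ therefore has fibres of rank at most $d$. This gives $2x\ge\operatorname{rk}\Omega+2d>4d$. ∎

**Lemma 5.6.** *Every connected abelian normal subgroup of $C_G(k)$ lies in $A$. Moreover $x<3d$.*

*Proof.* Let $X$ be a connected normal subgroup of $C_G(k)$ not inverted by $j$. Then $X^+=(X\cap H)^\circ\ne1$. Distinct $C_k$-conjugates of $X^+$ meet trivially, they lie in $X$, and $N^\circ_{C_k}(X^+)\le A\times H$. Computing the rank of their union gives
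$$x-d\le\operatorname{rk}X-\operatorname{rk}X^+.\tag{5.1}$$

If $X$ were abelian, it would centralise $X^+$ and so lie in $A\times H$. Then (5.1) would give $x\le2d$, contrary to Lemma 5.5. So every connected abelian normal subgroup of $C_G(k)$ is inverted by $j$. It is therefore centralised by $R_k\ge Y_k$, and so lies in $A\times H$. Being inverted by $j$, it lies in $A$.

Let $X_0$ be maximal among the connected abelian subgroups of $F=F(C_k)$ which are normal in $C_G(k)$. Since $Y_k\le F$, we have $X_0<F$. Define $X$ by $X/X_0=Z^\circ(F/X_0)$. Then $X$ is non-abelian, so (5.1) applies.

The group $X'\le X_0\le A$ contains no non-trivial 2-torus, so $\operatorname{rk}X'<d$. Take $1\ne y\in X^+$. Then $y^X\subseteq yX'$ and $C_X^\circ(y)\le A\times H$. Hence
$$\operatorname{rk}X\le\operatorname{rk}X'+\operatorname{rk}C_X(y)<2d+\operatorname{rk}X^+.$$
By (5.1), $x<3d$. ∎

### 5.4. The final count

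**Lemma 5.7.** *Let $(t,m)$ be a flag, and let $n\in C_G(m)$ be inverted by $t$, with $n^2\ne1$. Then $C_G^\circ(n)\le C_m$.*

*Proof.* The group $Z_k$ centralises $Y_k$, so it lies in $(N\cap M_k)^\circ\le C_k$. By Lemma 5.6, $Z_k\le A$. Thus $i$ and $j$ invert $Z_k$, and Lemma 5.3 applies to $Z_k$. The symmetric statements hold for $Z_i$ and $Z_j$.

We claim that $M_k=C_k$. Suppose that $X=[M_k,k]\le M_k'$ is non-trivial. It has no involutions: otherwise it would contain a non-trivial 2-torus, which would be central in $M_k$ and would contain $k$. So $k$ does not centralise $X$.

By Fact 2.1(4), after exchanging $i$ and $j$ if necessary, there is $g\in C_X^\circ(i)$ with $z=[g,k]\ne1$. The element $z$ lies in $M_k'\cap R_i$, so it centralises $Z_k$ and $Z_i$. It is centralised by $i$ and inverted by $k$, and $z^2\neq1$. So $C_G^\circ(z)$ is a $V$-subgroup not containing $k$, and is therefore soluble. Then $Z_i$ and $Z_k$ lie in a common heavy subgroup, forcing $Q_i=Q_k$. This contradiction proves the claim.

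Now conjugate so that $(t,m)=(j,k)$. We have $n^2\in C_k$. If $n^2$ is an involution, it equals $k$ and we are done. Otherwise $C_G^\circ(n^2)$ is a $V$-subgroup not containing $j$, so it is soluble. It contains $Z_k$, because $n^2=[j,n]$. By Lemma 5.3, it lies in $M_k=C_k$. ∎

We now bound two definable subsets of $I$.

Let $\Sigma_1$ be the set of involutions commuting with some involution of $E$. By Lemma 5.5,
$$\operatorname{rk}\Sigma_1\le2d+x<2x.$$

Let $\Sigma_2$ be the set of involutions inverting some maximal unipotent subgroup of $E$. Fix such a subgroup $P\cong K^+$. Since $d>r$, no involution centralises $P$. Suppose that distinct involutions $t_1,t_2$ invert $P$ and that $m\in\ell_{t_1}\cap\ell_{t_2}$. Then $t_1t_2$ centralises $P$, so it is not an involution. Lemma 5.7 gives $P\le C_m$, which is impossible.

So the sets $\ell_t$, for $t$ inverting $P$, are pairwise disjoint. These involutions $t$ therefore form a set of rank at most $x$. The subgroups $P$ form a family of rank $d$, so
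$$\operatorname{rk}\Sigma_2\le d+x<2x.$$

By Lemma 5.6, $\operatorname{rk}(G/N)=3x-3d<2x=\operatorname{rk}I$. So the involutions $t$ with $tN\cap I=\{t\}$ also form a set of rank less than $2x$. Hence there is an involution $t\notin\Sigma_1\cup\Sigma_2$ which inverts some $1\ne n\in N$. Write $n=ey$ with $e\in E$ and $y\in H$. All involutions of $N$ lie in $E$, and $t\notin\Sigma_1$, so $n^2\ne1$.

*Suppose that $e$ is semisimple or trivial.* Then $C_G^\circ(n)$ contains a non-trivial 2-torus of $E$, with involution $m'$ say. Take a Sylow 2-subgroup of $C_G^\circ(n)\langle t\rangle$ containing $t$, and let $m$ be the involution of its 2-torus. Then $m$ commutes with $t$ and $n$, and $m\ne t$. By Lemma 5.7, $m'\in C_m$, so $m'=m$. Thus $t\in\Sigma_1$, a contradiction.

*Suppose that $e\ne1$ lies in a maximal unipotent subgroup $P$.* Then $\langle n\rangle_{\rm def}\le P\times H$ projects onto $P$. The subgroup $U_{0,d}(\langle n\rangle_{\rm def})$ projects onto $P$ and trivially to $H$, so it equals $P$. Hence $t$ inverts $P$, and $t\in\Sigma_2$, a contradiction.

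This proves Theorem B. ∎
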